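# Spin correlations in the critical Ising model with a defect line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the scaling limit of all spin correlations in the critical square-lattice Ising model with a defect line, that is, with the couplings in finitely many rows replaced by arbitrary ferromagnetic ones. The limit depends on the defect through one explicit angle and is given by a hyperelliptic theta series. For two spins, this proves the formula predicted by Oshikawa and Affleck in 1996. Spins may also be placed on the defect, where they have Bariev's continuously varying dimension.

## 1. Introduction

### 1.1. Background

Changing the couplings of the critical planar Ising model along a line is a marginal perturbation, and a basic source of critical exponents that vary continuously with a parameter. The effect was discovered by Bariev [Bar], who computed the magnetization near the line. McCoy and Perk [MP] obtained the two-point function on the line, Kadanoff [Kad] studied further correlations along it, and the spectrum of the transfer matrix was found in [HP, AKS]. These computations do not reach spins in general position.

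Oshikawa and Affleck [OA] proposed a complete description. Folding the plane along the defect, they identified it with a Dirichlet boundary state of the $c=1$ orbifold theory, labelled by an angle. They predicted that

- the two-point function at arbitrary positions is an explicit ratio of theta functions;
- every translation-invariant modification of the couplings near the line has such a limit, for some value of the angle.

On the mathematical side, spin correlations of the homogeneous model were computed by Chelkak, Hongler and Izyurov [CHI1, CHI2], building on the discrete complex analysis of [CS]. Universality has since been established for isoradial graphs [CIM] and, in a recent preprint, for weak finite-range bulk interactions [OAI]. Exact results are also available for the magnetization in layered half-planes [CHM] and for a massive Kramers–Wannier interface [BL]. To our knowledge, the predictions of [OA] have not been derived from the lattice model.

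We prove both predictions for ferromagnetic nearest-neighbor defects of any strength and any finite width. We also extend the formula to any number of spins, on or off the defect.

### 1.2. Main results: convergence of correlations

Identify $\mathbb Z^2$ with $\mathbb Z+i\mathbb Z$. Give the horizontal edges of row $\ell$ a coupling $J_\ell>0$, and the vertical edges between rows $\ell$ and $\ell+1$ a coupling $J'_\ell>0$. Assume that all but finitely many of these numbers equal $\beta=\frac12\log(1+\sqrt2)$. Let $\mathbb E$ denote the limit of the Ising measures on growing boxes with free boundary conditions. Define $\varphi\in(0,\frac\pi2)$ and $\kappa\in(0,1)$ by
$$\cot\varphi=\tau:=\prod_{\ell\in\mathbb Z}e^{2J_\ell}\tanh J'_\ell,\qquad \kappa:=\frac{2\varphi}{\pi}.\tag{1.1}$$
The homogeneous model has $\varphi=\frac\pi4$. If a single vertical coupling is changed to $J'$, then $\tan(\varphi-\frac\pi4)=\sinh(\beta-J')/\sinh(\beta+J')$, as in [OA].

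Let $n$ be even and let $v_1,\dots,v_n\in\mathbb C$ be distinct. We approximate them by vertices $v_j^\delta$ with $\delta v_j^\delta\to v_j$. Each real $v_j$ comes with a fixed integer $\ell_j$, and $v_j^\delta$ is required to lie in row $\ell_j$. We write
$$x_j=\operatorname{Re}v_j,\qquad y_j=|\operatorname{Im}v_j|,\qquad w_j=x_j+iy_j,\qquad C_\sigma=2^{5/48}e^{\frac32\zeta'(-1)}.$$

**Theorem 1.1.** *Let $v_1,v_2\notin\mathbb R$, and let $\mathsf q$ be the elliptic nome of the modulus $\mathsf k=|w_1-w_2|/|w_1-\bar w_2|$. Then, as $\delta\to0$,*
$$\delta^{-1/4}\,\mathbb E[\sigma_{v_1^\delta}\sigma_{v_2^\delta}]\ \to\ C_\sigma^2\,(4y_1y_2\mathsf k^2)^{-1/8}\,\frac{\sum_\nu \mathsf q^{\nu^2/2}\cos2\nu\varphi}{\sum_{\nu\in\mathbb Z}\mathsf q^{\nu^2}}.\tag{1.2}$$
*The upper sum runs over $\mathbb Z$ if the points are on the same side of the defect, and over $\mathbb Z+\frac12$ otherwise. At $\mathsf k=0$ the formula is understood by continuity.*

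These are formulae (13) and (14) of the first paper in [OA].

To state the general result, assume first that $x_1<\dots<x_n$. Let $B=\{j:y_j>0\}$ and $N=|B|$. For $j\in B$, put $s_j=\operatorname{sign}\operatorname{Im}v_j$ and let $I_j$ be the slit $[\bar w_j,w_j]$. Off the slits, set
$$Y(z)=\prod_{j\in B}\sqrt{(z-w_j)(z-\bar w_j)}\sim z^N,\qquad \mathsf P=\Big[\frac1{2\pi i}\oint_{I_j}\frac{z^m\,dz}{Y(z)}\Big]_{j\in B,\ 0\le m<N}.$$
The matrix $\mathsf P$ is invertible, since a holomorphic differential with zero $a$-periods vanishes. Hence the conditions
$$T_j'(z)=\frac1{Y(z)}\Big(R_j(z)+\mathbb 1_{j\notin B}\frac{Y(x_j)}{z-x_j}\Big),\qquad \oint_{I_i}T_j'\,dz=2\pi i\,\delta_{ij}\quad(i\in B)$$
determine polynomials $R_j$ of degree less than $N$. Let $T_j$ be the primitive in the slit upper half-plane with $T_j(z)=\log z+o(1)$ at infinity. Put $M_{ij}=\operatorname{Re}T_i(w_j)$; if $i=j\notin B$, first subtract $\log|z-x_j|$. With $\varepsilon_j=(-1)^{j-1}$ and $W(p)=\frac12\sum_{i,j} M_{ij}p_ip_j$, define
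$$\langle\sigma_{v_1}\cdots\sigma_{v_n}\rangle:=Z\,\Theta,\qquad \Theta=\sum_m\Big(\prod_{j\in B}s_j^{m_j}\Big)e^{W(\kappa\varepsilon+2m)},\tag{1.3}$$
$$Z=|\det\mathsf P|^{-1/2}\prod_{j\in B}(y_j/2)^{-1/8}\prod_{i<j,\ i,j\in B}|(w_i-w_j)(w_i-\bar w_j)|^{-1/4}.$$
The sum is over $m\in\mathbb Z^n$ supported on $B$ with $\sum m_j=0$. It converges because $W$ is negative definite on this lattice, by Riemann's bilinear relations.

Finally, put
$$\varrho_j(\delta)=C_\sigma\delta^{1/8}\quad(j\in B),\qquad \varrho_j(\delta)=\mathbb E[\sigma_{i\ell_j}\sigma_{i\ell_j+\lfloor1/\delta\rfloor}]^{1/2}\quad(j\notin B).$$

**Theorem 1.2.** *For a fixed set of real points, the function (1.3) extends continuously to configurations in which some of the $x_j$ coincide. For all distinct $v_1,\dots,v_n$, as $\delta\to0$,*
$$\frac{\mathbb E[\sigma_{v_1^\delta}\cdots\sigma_{v_n^\delta}]}{\varrho_1(\delta)\cdots\varrho_n(\delta)}\ \to\ \langle\sigma_{v_1}\cdots\sigma_{v_n}\rangle>0 .$$
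*Moreover, $\varrho_j(\delta)=\delta^{\kappa^2/2+o(1)}$ for $j\notin B$.*

Thus the spins in every fixed row have dimension $2\varphi^2/\pi^2$. If all the points are real, the limit is $\prod_{i<j}|x_i-x_j|^{(-1)^{i+j}\kappa^2}$.

We work in the full plane only and do not treat multi-spin defects. For spins on the defect, we do not prove that $\delta^{-\kappa^2/2}\varrho_j(\delta)$ tends to a constant.

### 1.3. Outline of the proofs and organization of the paper

The main idea is taken from [CHI2], where its key lemma is credited to [CIM]. The ratio of two spin correlations that differ by one lattice step is a value of a fermionic spinor next to its ramification point. A Cauchy formula turns this value into a macroscopic contour integral against a second spinor, and the integral passes to the limit.

In [CHI2] the second spinor is an explicit discrete version of $z^{-1/2}$. On a defect the relevant power is $z^{-\kappa}$, and we have no explicit discrete version of it. We use another fermionic observable instead, and remove the resulting unknown factor by translation invariance. The other new ingredients are a regularity theory across the defect and an explicit solution of the limiting boundary value problem.

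Section 2 collects the discrete identities. Section 3 introduces the boundary value problem and states two convergence theorems, which are proved in Section 4. Section 5 deduces the main results, using properties of (1.3) that are established in Section 6. The Appendix contains an estimate for the discrete Cauchy kernel.

## 2. Combinatorics of the Ising model with a defect

### 2.1. The fermionic observable

We recall the formalism of Kadanoff and Ceva [KC]; see [CCK] or [CHI2, Section 2] for details. Let $\Lambda$ be a box with free boundary conditions. Its outer face counts as a face. A *corner* $c$ consists of a vertex $c^\circ$ and an incident face $c^\bullet$, and inner corners are drawn at $\frac12(c^\circ+c^\bullet)$.

Fix an inner face $u$ and a set $V$ of an odd number of vertices. Put
$$X(c)=\mathbb E_\Lambda\Big[\sigma_{c^\circ}\prod_{v\in V}\sigma_v\prod_{(vv')\text{ crossing }\gamma}e^{-2J_{vv'}\sigma_v\sigma_{v'}}\Big],$$
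where $\gamma$ is a dual path from $u$ to $c^\bullet$. As $c$ moves, $\gamma$ follows $c^\bullet$, and a factor $-1$ is inserted whenever $c^\circ$ crosses $\gamma$. Then $X$ is two-valued. It changes sign around every edge, every vertex outside $V$, and every face other than $u$.

Let $c',c,c''$ be consecutive corners around an edge with coupling $J$, where $c'$ shares its vertex with $c$ and $c''$ shares its face. Expanding $e^{-2J\sigma\sigma'}$ gives
$$X(c')=\cosh 2J\cdot X(c)-\sinh2J\cdot X(c'').\tag{2.1}$$

The phase $\omega_c=e^{-i\pi/4}\exp(\frac i2\arg(c^\bullet-c^\circ))$ changes sign around every edge, vertex and face. We fix its values by taking the argument in $(-\frac\pi2,\frac{3\pi}2)$, and transfer the resulting signs to $X$. In this gauge, $X$ is a spinor ramified only at $u$ and $V$.

Call a corner left (L) or right (R) according to the position of its face relative to its vertex. The two lower corners of an edge are one of each kind, and so are the two upper ones. Equation (2.1) becomes
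$$(X_L\pm X_R)^{\rm upper}=t^{\pm1}(X_L\pm X_R)^{\rm lower},\tag{2.2}$$
with $t=e^{2J}$ for a horizontal edge and $t=\tanh J$ for a vertical one. A real function or spinor satisfying (2.2) will be called a *solution*. Where the couplings are critical, this means that $\bar\omega X$ is s-holomorphic.

### 2.2. The maximum principle and the Cauchy formula

For two solutions $X$ and $Q$, assign the value $X(c)Q(c)$ to the segment from $c^\circ$ to $c^\bullet$. By (2.2), this discrete form is closed around every edge. We denote its integral over a closed contour by $[X,Q]$. Taking $Q=X$ defines a function $H$ on vertices and faces with
$$H(c^\bullet)-H(c^\circ)=X(c)^2 .$$
For the observable, $H$ is single-valued on all of $\Lambda$, including the outer face. The next lemma is known for arbitrary planar ferromagnets; cf. [Che].

**Lemma 2.1.** *If the value of $H$ at a face other than $u$ is at least its values at all adjacent faces, then all these values are equal. The same holds for vertices outside $V$, with the inequality reversed.*

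*Proof.* We use the convention (2.1). If $c$ is a corner of such a face, then $|X(c)|\ge|X(c')|$. If $X(c)\ne0$, then (2.1) gives $X(c)X(c'')>0$. Going around the face would then preserve the sign of $X$, which is impossible. So $X$ vanishes at all corners of the face. The value of $H$ there equals its value at the vertices of the face, and hence is at most its values at adjacent faces.

For a vertex, $|X(c)|\ge|X(c'')|$ gives $X(c)X(c')>0$ unless $X(c)=0$, and we conclude in the same way. ∎

Since $H(c^\bullet)\ge H(c^\circ)$, the function $H$ obeys the maximum principle in regions avoiding $u$, and the minimum principle in regions avoiding $V$.

**Lemma 2.2** (cf. [CHI2, Section 4.3]). *Let $X$ and $Q$ be solutions inside a simple contour, ramified there only at $c^\bullet$ and only at $c^\circ$, respectively. Then $|[X,Q]|=2|X(c)Q(c)|$.*

*Proof.* The form is single-valued and closed in the complement of the segment $[c^\circ,c^\bullet]$. Shrink the contour onto the two sides of this segment. They carry opposite values of $XQ$ and are traversed in opposite directions. ∎

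## 3. Fermionic observables in the continuum and convergence theorems

### 3.1. The defect condition

Let $f$ be holomorphic off $\mathbb R$, with continuous boundary values $f_+$ from above and $f_-$ from below. The *defect condition* is
$$\operatorname{Re}f_+=\tau\operatorname{Re}f_-,\qquad \operatorname{Im}f_+=\tau^{-1}\operatorname{Im}f_- .\tag{3.1}$$
For a spinor it is imposed on each local branch. If $f$ and $g$ satisfy (3.1), the form $\operatorname{Im}(fg\,dz)$ is closed across $\mathbb R$. We put $h=\operatorname{Im}\int f^2dz$.

In the upper half-plane $\mathbb H$, let $f^*(z)=\overline{f(\bar z)}$ and $\chi_\pm=f\pm if^*$. If $f_-=p+iq$, then (3.1) gives $\chi_\pm=(\tau p\pm q)(1\pm i/\tau)$. Hence (3.1) is equivalent to
$$\chi_\pm\in e^{\pm i\varphi}\mathbb R\quad\text{on }\mathbb R .\tag{3.2}$$
Reversing the sign of $f$ in the lower half-plane exchanges $\chi_+$ and $\chi_-$.

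If $f$ is ramified at $v\in\mathbb R$, we cut along $\mathbb R$ to the right of $v$. By (3.2),
$$\chi_\pm(z)=(-i(z-v))^{\pm\kappa}\,\Phi_\pm(z),$$
where $\Phi_\pm$ are real on $\mathbb R$ and therefore extend to a punctured neighborhood of $v$. For two such spinors, folding a small circle gives
$$\operatorname{Im}\oint fg\,dz=\frac\pi2\operatorname*{res}_v\big(\Phi^f_+\Phi^g_-+\Phi^f_-\Phi^g_+\big).\tag{3.3}$$

**Definition 3.1.** The *type* of $f$ at a ramification point $v$, and the coefficients $f_0,f_1$, are defined as follows.

- Let $v\notin\mathbb R$ and $f=(z-v)^{-1/2}(f_0+f_1(z-v)+\dots)$. Then $f$ has *spin type* if $f_0\in e^{i\pi/4}\mathbb R$, and *disorder type* if $f_0\in e^{-i\pi/4}\mathbb R$.
- At $v\in\mathbb R$, it has *spin type* if $\Phi_+$ and $\Phi_-=f_0+f_1(z-v)+\dots$ are holomorphic.
- At $v\in\mathbb R$, it has *disorder type* if $\Phi_-/(z-v)$ and $(z-v)\Phi_+=f_0+f_1(z-v)+\dots$ are holomorphic.

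In each case $h$ is single-valued near $v$. Suppose that $f$ has spin type and $f_0\neq0$. For $v\notin\mathbb R$ we have $h\sim|f_0|^2\log|z-v|$. For $v\in\mathbb R$, the leading non-constant term of both $h(z)$ and $h(\bar z)$, $z\in\mathbb H$, is
$$\frac{f_0^2}{4}\cdot\frac{\operatorname{Re}\,(-i(z-v))^{1-2\kappa}}{1-2\kappa},$$
with the last fraction read as $\log|z-v|$ when $\kappa=\frac12$. Its numerator is positive because $|1-2\kappa|<1$. So *$h$ tends to $-\infty$ or has a strict local minimum at $v$*.

For disorder type, the sign is reversed and $\kappa$ becomes $1-\kappa$. So, if $f_0\ne0$, then $h$ tends to $+\infty$ or has a strict local maximum.

**Lemma 3.2.** *Let $f$ satisfy (3.1) near its ramification point $v$ and grow at most like a power of $|z-v|^{-1}$. Assume that $h$ is single-valued. If $h$ obeys the maximum (respectively, minimum) principle in all small discs centered at $v$, then $f$ has spin (respectively, disorder) type.*

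*Proof.* Let $v\in\mathbb R$. The functions $\Phi_\pm$ are meromorphic. Suppose the most singular power in $\chi_\pm$ is $(z-v)^{-\nu}$ with $\nu>1$. This power occurs in $f$ or in $f^*$. In the corresponding half-plane, the leading term of $h$ is the imaginary part of a nonzero multiple of $(z-v)^{1-2\nu}$. As $2\nu-1>1$, this is unbounded both above and below, a contradiction.

Thus $\Phi_-$ is holomorphic and $\Phi_+$ has at most a simple pole. By (3.3), single-valuedness of $h$ means that $\Phi_-(v)\operatorname{res}_v\Phi_+=0$. So $f$ has one of the two types. The behavior of $h$ described above decides which one, unless both factors vanish, in which case $f$ has both types.

For $v\notin\mathbb R$, the same argument excludes the powers below $-\frac12$, and single-valuedness gives $f_0^2\in i\mathbb R$. ∎

### 3.2. The boundary value problem

Fix $k\in\{1,\dots,n\}$. *Problem $(\mathrm P_k)$* asks for a spinor $f$ ramified at $v_1,\dots,v_n$ that satisfies (3.1), is $O(1/z)$ at infinity, has disorder type at $v_k$, and has spin type at the other points.

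**Proposition 3.3.** *A solution of $(\mathrm P_k)$ with $f_0=0$ at $v_k$ vanishes identically. In particular, the solution is unique up to a real factor.*

*Proof.* Such an $f$ has spin type at all the points. The function $h$ is single-valued and upper semicontinuous on the sphere, and subharmonic off $\mathbb R$. Suppose $f\not\equiv0$. By (3.1), $h$ is non-constant in both half-planes, so it attains its maximum at some $x\in\mathbb R\cup\{\infty\}$. If $x=\infty$, we pass to $z^{-1}f(-1/z)$, which again satisfies (3.1); so we may assume that $x$ is finite.

Suppose $x$ is a marked point. Then $f_0=0$ there, so $\nabla h$ tends to zero at $x$. This contradicts Hopf's lemma.

Otherwise, $\operatorname{Im}f_\pm^2(x)=0$, and Hopf's lemma gives $\operatorname{Re}f_+^2(x)<0<\operatorname{Re}f_-^2(x)$. Thus $f_+(x)$ is imaginary, $f_-(x)$ is real, and both are nonzero. This contradicts (3.1). ∎

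### 3.3. Convergence theorems

We say that solutions $X^\delta$ *converge* to $f$ if $\delta^{-1/2}X^\delta(c)$ is locally bounded as a function of $\delta c$, also near $\mathbb R$, and
$$\delta^{-1/2}X^\delta(c)-\operatorname{Re}[\omega_cf(\delta c)]\to0$$
locally uniformly off $\mathbb R$. Ramification points are excluded from both requirements.

**Theorem 3.4.** *Let $X^\delta$ be the observable with $V=\{v_j^\delta\}_{j\ne k}$ and $u=v_k^\delta+\frac{1+i}2$, in boxes $\Lambda^\delta$ such that $\delta\Lambda^\delta$ exhaust the plane. Then suitable real multiples of $X^\delta$ converge to a nonzero solution of $(\mathrm P_k)$.*

Let $f_0\neq0$ and $f_1$ be the coefficients of this solution at $v_k$. Define
$$\mathcal A_k(e)=\tfrac12\operatorname{Re}[ef_1/f_0]\quad(v_k\notin\mathbb R,\ e\in\{1,i\}),\qquad \mathcal A_k(e)=\kappa f_1/f_0\quad(v_k\in\mathbb R,\ e=1).$$

**Theorem 3.5.** *As $\delta\to0$,*
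$$\frac{\mathbb E[\sigma_{v_k^\delta+e}\prod_{j\ne k}\sigma_{v_j^\delta}]}{\mathbb E[\prod_j\sigma_{v_j^\delta}]}=1+\delta\mathcal A_k(e)+o(\delta).$$

## 4. Proofs of the convergence theorems for fermionic observables

### 4.1. Regularity across the defect

We use three facts from [CS, Section 3]. They concern an unramified solution in a disc of radius $R\ge R_0$ in which all couplings are critical.

1. At the center, $X^2\le CR^{-1}\operatorname{osc}H$.
2. If $H$ has constant sign, its values in the concentric disc of radius $R/2$ are comparable up to an absolute constant (Harnack's inequality).
3. If $\delta^{-1/2}X^\delta$ is locally bounded, then a subsequence converges to a holomorphic function.

In (3), difference quotients converge as well, since $X$ is discrete harmonic on each of the four translation classes of corners.

Near the defect we rely on the following estimate, which is proved in the Appendix. Constants may depend on the couplings.

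**Lemma 4.1.** *If $X$ is an unramified solution in a disc $D(c,R)$ with $R\ge2$, then*
$$|X(c)|+R\,|X(c+1)-X(c)|\le CR^{-2}\sum_{D(c,R)}|X| .$$

**Lemma 4.2.** *Let $x\in\mathbb R$ and $a\geq 1$. Let $X$ be an unramified solution in $D(x,2R)$ with $|X(c)|\le K(R/|\operatorname{Im}c|)^a$. Then $|X|\le C_aK$ in $D(x,R)$.*

*Proof.* This is the Hardy–Littlewood argument. Let $p=1/(2a)$, so that $\sum|X|^p\le CK^pR^2$. Let $d$ be the distance to the boundary of $D(x,2R)$, and let $c$ maximize $d^2|X|^p$. In $D(c,d(c)/2)$ we have $|X|^p\le4|X(c)|^p$, so Lemma 4.1 gives
$$|X(c)|\le C\,d(c)^{-2}|X(c)|^{1-p}\sum|X|^p .$$
(For $d(c)<4$ this is trivial.) Hence $\max d^2|X|^p\le CK^pR^2$. ∎

**Lemma 4.3.** *If $\delta^{-1/2}X^\delta$ is locally bounded, then a subsequence converges to some $f$ satisfying (3.1). If $X^\delta\to f$ and $Q^\delta\to g$, then:*

- *$H^\delta\to h/\sqrt2$ locally uniformly, up to additive constants;*
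- *$[X^\delta,Q^\delta]\to2^{-1/2}\operatorname{Im}\oint fg\,dz$ along rectangular contours;*
- *$\delta^{-1}(Q^\delta(\cdot-e)-Q^\delta)\to-eg'$ for $e=1$, and also for $e=i$ away from $\mathbb R$.*

*Proof.* Extract a limit off $\mathbb R$ by (3). By Lemma 4.1, horizontal differences of $F=\delta^{-1/2}X^\delta$ are $O(\delta)$.

Fix a column, and let $S_\ell^\pm=F_L\pm F_R$ be formed from the two corners just above its vertex in row $\ell$. By (2.2),
$$S^\pm_{\ell+1}=(e^{2J_{\ell+1}}\tanh J'_\ell)^{\pm1}S_\ell^\pm+O(\delta).$$
At these corners $\omega=e^{\pm i\pi/8}$, so $S^+\to2\cos\frac\pi8\operatorname{Re}f$ and $S^-\to-2\sin\frac\pi8\operatorname{Im}f$. Hence $f$ is Lipschitz up to $\mathbb R$ from each side and satisfies (3.1).

For the sums, one step of a horizontal or vertical zigzag contributes $2^{-1/2}\operatorname{Im}(fg\,dz)+o(\delta)$ away from $\mathbb R$. The steps near $\mathbb R$ are negligible by boundedness. The last claim follows from (3) and Lemma 4.1. ∎

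### 4.2. Proof of Theorem 3.4

Let $\mathcal D$ be a large closed disc with small open discs around $v_1,\dots,v_n$ removed. The observable cannot vanish on $\delta^{-1}\mathcal D$. Otherwise (2.2), applied row by row, would make it vanish in the small discs too, whereas $|X^\delta(v_k^\delta,u)|=\mathbb E_{\Lambda^\delta}[\prod_j\sigma_{v_j^\delta}]>0$. We can therefore normalize $X^\delta$ so that $H^\delta$ has minimum $0$ and maximum $1$ on $\delta^{-1}\mathcal D$.

By Lemma 2.1, $H^\delta\le1$ outside the small disc around $v_k$, and $H^\delta\ge0$ outside the other small discs. So in each small disc one of $H^\delta$ and $1-H^\delta$ is non-negative. Apply (2) along chains of discs starting in $\mathcal D$, separately in each half-plane, and then apply (1). This gives, for some $a\ge1$,
$$\delta^{-1/2}|X^\delta(c)|\le C\operatorname{dist}(\delta c,\mathbb R\cup\{v_1,\dots,v_n\})^{-a}$$
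on bounded sets. In the finitely many rows where (1) and (2) do not apply, the bound follows from (2.2).

By Lemma 4.2, $\delta^{-1/2}X^\delta$ is locally bounded away from the marked points, with at most power growth near them. Since $0\le H^\delta\le1$ outside the large disc, (1) and Lemma 4.2 also give the bound $C|z|^{-1/2}$ at every fixed large $z$, once $\delta$ is small.

Let $f$ be a subsequential limit from Lemma 4.3. It is nonzero, because $H^\delta$ converges uniformly on $\mathcal D$. The function $h$ is single-valued and inherits the maximum and minimum principles, so Lemma 3.2 gives the required types.

As $n$ is even, $f$ is unramified at infinity. By (3.2), the functions $\chi_\pm$ extend by reflection to a neighborhood of infinity. They tend to zero there, and so are $O(1/z)$.

Thus $f$ solves $(\mathrm P_k)$. By Proposition 3.3 and the normalization, it is determined up to sign. ∎

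### 4.3. Proof of Theorem 3.5

Take $\Lambda^\delta$ so large that the two correlations in the statement differ from their finite-volume versions by factors $1+o(\delta)$. Let $X\to f$ be as in Theorem 3.4, and put $v=v_k^\delta$. The face $u$ is incident to both $v$ and $v+e$. If $c$ and $\tilde c$ are the corresponding corners, then the ratio to be computed is $|X(\tilde c)/X(c)|$.

*The test spinor.* We choose a reference model that is invariant under translation by $e$, together with a row.

- If $v_k\in\mathbb R$, take the given model and the row $\ell_k$.
- Otherwise, take the homogeneous model and the row $\lfloor1/\delta\rfloor$.

Mark the vertices of this row with abscissae $0$ and $\lfloor1/\delta\rfloor$. Let $Q$ be the normalized observable of Theorem 3.4 for these two points, with the disorder at the second one.

By Proposition 3.3, the limit $g$ of $Q$ is explicit. In the first case it is a multiple of the spinor with
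$$\chi_+=0,\qquad\chi_-=e^{-i\varphi}z^{-\kappa}(z-1)^{\kappa-1}.\tag{4.1}$$
In the second case it is a multiple of $((z-i)(z-1-i))^{-1/2}$. In both cases $g_0\ne0$ at the first point. Translate $Q$ so that this point moves to $v$. Near $v$, both $Q$ and $Q(\cdot-e)$ are solutions for the given model.

*The Cauchy formula.* Use a small macroscopic square around $v_k$ as the contour. By (3.3), or by the residue theorem, $\operatorname{Im}\oint fg\,dz$ is a nonzero multiple of $f_0g_0$. The same computation gives
$$\frac{\operatorname{Im}\oint f\,(-eg')\,dz}{\operatorname{Im}\oint fg\,dz}=\mathcal A_k(e)+b,$$
where $b=(\kappa-1)g_1/g_0$ if $v_k\in\mathbb R$, and $b=-\frac12\operatorname{Re}[eg_1/g_0]$ otherwise. Lemmas 2.2 and 4.3 now yield
$$\Big|\frac{X(\tilde c)}{X(c)}\Big|=K_\delta\Big|\frac{[X,Q(\cdot-e)]}{[X,Q]}\Big|=K_\delta\big(1+\delta\mathcal A_k(e)+\delta b+o(\delta)\big),\tag{4.2}$$
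with $K_\delta=|Q(c)/Q(\tilde c-e)|$. The numbers $K_\delta$ and $b$ depend only on the test spinor and on $e$.

*Calibration.* Apply (4.2) in the reference model, moving first one and then the other of its two marked points by $e$. By translation invariance, the product of the two ratios is $1$.

The two coefficients $\mathcal A$ are opposite. In the first case they are $\pm\kappa^2$, by (4.1) and its mirror image. In the second case they are $\pm\frac14\operatorname{Re}e$. Therefore $K_\delta(1+\delta b)=1+o(\delta)$, and (4.2) is the claim. ∎

## 5. Correlation functions in the continuum and proofs of the main theorems

We say that the *location* of a marked point is the upper half-plane, the lower half-plane, or the row $\ell_j$. Fix the locations of all points.

Theorem 3.5 holds for every choice of approximating vertices. Hence it holds locally uniformly in the configuration, and $\mathcal A_k(e)$ is continuous. Multiplying along lattice paths, we obtain on each connected component of the configuration space a positive function $\widetilde G$ with logarithmic derivatives $\mathcal A_k(e)$. Ratios of spin correlations converge to the corresponding ratios of values of $\widetilde G$.

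A *chamber* is the set of configurations with given locations and $x_1<\dots<x_n$. Write $G=Z\Theta$ for the function (1.3). The next proposition is proved in Section 6.

**Proposition 5.1.**

(i) *On each chamber, $G$ is a positive multiple of $\widetilde G$.*

(ii) *If the $x_j$ are fixed and $y_j\to0$ for all $j\in B$, then*
$$G\sim\prod_{j\in B}(y_j/2)^{\kappa^2/2-1/8}\prod_{i<j}|x_i-x_j|^{(-1)^{i+j}\kappa^2}.$$

(iii) *For $n=N=2$, the function $C_\sigma^2G$ equals the right-hand side of (1.2).*

*Proof of Theorems 1.1 and 1.2.* By (i), each list of locations $\mathbf t=(t_1,\dots,t_n)$ has a normalizing factor $\mathcal N_{\mathbf t}(\delta)>0$ such that, on the corresponding chamber,
$$\mathbb E\Big[\prod_j\sigma_{v_j^\delta}\Big]\sim\mathcal N_{\mathbf t}(\del)\,G .$$
We must show that $\mathcal N_{\mathbf t}\sim\prod_j\varrho_j$.

*Two points with the same location.* For a row, the claim is the definition of $\varrho_j$.

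For a half-plane, put both points in a disc that avoids $\mathbb R$. By Griffiths' inequalities, their correlation lies between those of the homogeneous model in this disc with free and with plus boundary conditions. We use the first lemma of [CHI2, Section 5.3], rewritten for our lattice spacing. It states that, for any $\eta>0$, there are pairs of points on a lattice diagonal, arbitrarily close to the center, for which both bounds are within a factor $1\pm\eta$ of $C_\sigma^2\delta^{1/4}|v_1-v_2|^{-1/4}$ when $\delta$ is small. By (iii), $G\sim|v_1-v_2|^{-1/4}$ as the points merge. Hence $\mathcal N_{(t,t)}\sim C_\sigma^2\delta^{1/4}$.

*Factorization.* For a pairing $\pi$ of $\{1,\dots,n\}$, let $E_\pi$, $G_\pi$ and $\mathcal N_\pi$ be the products of the corresponding two-point quantities. Griffiths' inequality and Newman's Gaussian inequality [New] state that, for every pairing $\pi_0$,
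$$E_{\pi_0}\le\mathbb E\Big[\prod_j\sigma_{v_j^\delta}\Big]\le\sum_\pi E_\pi .\tag{5.1}$$
The lower bound, at one fixed configuration, gives $\mathcal N_\pi\le C\mathcal N_{\mathbf t}$ for all $\pi$.

Suppose that for every $\eta>0$ the chamber contains a configuration with $|G_{\pi_0}/G-1|<\eta$ and $G_\pi/G<\eta$ for all $\pi\ne\pi_0$. Dividing (5.1) by $\mathcal N_{\mathbf t}G$ at such configurations shows that $\mathcal N_{\mathbf t}\sim\mathcal N_{\pi_0}$.

By (ii), this hypothesis holds for $\pi_0=\{12\}\{34\}\cdots$. Indeed, first take all the gaps $x_{2j}-x_{2j-1}$ small, and then take the $y_j$ much smaller. For $n=4$ it also holds for $\pi_0=\{14\}\{23\}$, by taking $x_3-x_2$ small.

*Conclusion.* Applying both factorizations to the list $(s,t,t,s)$ gives
$$\mathcal N_{(s,t)}\mathcal N_{(t,s)}\sim\mathcal N_{(s,s)}\mathcal N_{(t,t)}.$$
The model and the two-point asymptotics (ii) are invariant under reflection in a vertical line, so $\mathcal N_{(s,t)}\sim\mathcal N_{(t,s)}$. This settles $n=2$, and the first factorization then settles all $n$.

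Configurations with coinciding $x_j$ lie on the boundaries of chambers. They are covered by the convergence of ratios and the continuity of $\widetilde G$.

Finally, Theorem 3.5 and (4.1) give
$$\frac{\mathbb E[\sigma_{i\ell}\sigma_{i\ell+m+1}]}{\mathbb E[\sigma_{i\ell}\sigma_{i\ell+m}]}=1-\frac{\kappa^2+o(1)}m,$$
whence $\varrho_j=\delta^{\kappa^2/2+o(1)}$ for $j\notin B$. This proves Theorem 1.2, and Theorem 1.1 follows by (iii). ∎

## 6. Explicit formulae

The shape of (1.3), and of the solution constructed below, is suggested by the bosonization of [OA] and by Al. Zamolodchikov's computation of twist-field correlations [Zam]. The identities of Lemma 6.1 are variants of Rauch's variational formulae; cf. [Zam, KK].

### 6.1. Abelian integrals

Let $\Sigma$ be the Riemann surface of $Y$, with sheet exchange $\iota$. We identify one sheet with the slit sphere $\Omega$. Let $\mathcal B(z,w)$ be the fundamental bidifferential of $\Sigma$ [Fay]. It is the unique symmetric bidifferential with a unit double pole on the diagonal, no other poles, and zero periods around the slits. By uniqueness, $\mathcal B(\iota z,\iota w)=\mathcal B(z,w)$. Put
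$$r(z,w)=\int_\infty^z\!\!\int_\infty^w\Big(\mathcal B(z,w)-\mathcal B(z,\iota w)-\frac{dz\,dw}{(z-w)^2}\Big),$$
and $r=0$ if $N=0$. This is a symmetric holomorphic function on $\Omega\times\Omega$, real for real arguments.

The differential $(\partial_zr+(z-w)^{-1})dz$ is odd under $\iota$ and has zero periods around the slits. Its poles are simple and lie over $w$ and $\infty$. Hence
$$\partial_zr(z,w)+\frac1{z-w}=\frac1{Y(z)}\Big(R_w(z)+\frac{Y(w)}{z-w}\Big),\qquad\deg R_w<N.\tag{6.1}$$
Its period along a contour enclosing both $w$ and a slit is $2\pi i$. Letting $w\to w_j$, we find that
$$T_j(z)=\log(z-w_j)+r(z,w_j)\qquad\text{for all }j.\tag{6.2}$$
In particular, $M$ is symmetric, and $M_{jj}=r(x_j,x_j)$ for $j\notin B$.

On the real axis, $\operatorname{Im}T_i$ equals $\pi$ to the left of $x_i$ and $0$ to the right. For $j\in B$, the values of $T_i$ on opposite banks of $I_j$ average to $T_i(w_j)$. Therefore
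$$\operatorname{Im}T_i(w_j)=\pi\mathbb 1_{i>j}+\tfrac\pi2\mathbb 1_{i=j},\qquad j\in B.\tag{6.3}$$

Fix $j\in B$. Near $\lambda=w_j$ we use the coordinates $\zeta=\sqrt{z-\lambda}$ and $\xi=\sqrt{w-\lambda}$, with $\arg(z-\lambda)\in(-\frac\pi2,\frac{3\pi}2)$ and likewise for $w$. The function $T_i(z)-T_i(\lambda)=\alpha_i\zeta+O(\zeta^3)$ is odd in $\zeta$.

The integrand defining $r$ equals $2\,d\zeta\,d\xi/(\zeta+\xi)^2$ plus a holomorphic term that is invariant under $(\zeta,\xi)\mapsto(-\zeta,-\xi)$. Together with (6.2), this gives
$$r(z,w)=-2\log(\zeta+\xi)+T_j(z)+T_j(w)-T_j(\lambda)+\Xi(\zeta,\xi).\tag{6.4}$$
Here $\Xi=2b\,\zeta\xi+\dots$ is holomorphic, vanishes on both axes, and satisfies $\Xi(-\zeta,-\xi)=\Xi(\zeta,\xi)$.

**Lemma 6.1.** *The Wirtinger derivatives with respect to $\lambda=w_j$ are*
$$\partial_\lambda W(p)=\tfrac18\Big(\sum_i\alpha_ip_i\Big)^2,\qquad \partial_\lambda\log Z=\tfrac14b .$$

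*Proof.* By (6.3), and since $\det\mathsf P$ is real, $M$ and $\log Z$ are restrictions of holomorphic functions of the $2N$ branch points. So we may differentiate in $\lambda$ with the other branch points fixed.

Write $Y=\zeta Y_1$ and put $\eta(z)=\partial_\xi r(z,w)|_{\xi=0}$. This is a single-valued function on $\Omega$ that vanishes at infinity. By (6.4) and (6.1),
$$\eta=-\frac2\zeta+\alpha_j+2b\zeta+\dots,\qquad \eta'(z)=\frac{Y_1(\lambda)}{Y(z)}\Big(\frac1{z-\lambda}-S(z)\Big),$$
where $S$ is a polynomial of degree less than $N$. Comparing the two expressions, we get
$$b=-Y_1'(\lambda)/Y_1(\lambda)-S(\lambda).$$

The function $\partial_\lambda T_i'$ has the same form as $\eta'$ and has zero periods, so it is a multiple of $\eta'$. Matching the singularities gives $\partial_\lambda T_i=\alpha_i\eta/4$. By (6.2), $\eta(w_l)=\alpha_l$ for $l\neq j$. Evaluating at $w_l$, or comparing constant terms in $\zeta$ if $l=j$, we obtain $\partial_\lambda M_{il}=\alpha_i\alpha_l/4$. This is the first identity.

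Next, $\partial_\lambda(z^m/Y)$ has the same periods as
$$\frac1{2Y}\Big(\lambda^mS(z)+\frac{z^m-\lambda^m}{z-\lambda}\Big).$$
Taking the trace over $0\le m<N$ gives $\partial_\lambda\log\det\mathsf P=S(\lambda)/2$. The remaining factors of $Z$ contribute $-\frac18\sum_{\lambda'\ne\lambda}(\lambda-\lambda')^{-1}=-Y_1'(\lambda)/(4Y_1(\lambda))$, where the sum is over branch points. The second identity follows. ∎

### 6.2. Solution of the boundary value problem

Let $\mathbf 1_j$ denote the coordinate vectors, and put $U_p=\sum_jp_jT_j$. Fix $k$, and consider the vectors
$$p=\kappa\varepsilon-\varepsilon_k\mathbf 1_k+2m,\qquad m\in\mathbb Z^n\text{ supported on }B,$$
with the signs $\operatorname{sg}(p)=(-1)^{m_k}\prod_{j\in B}(-s_j)^{m_j}$. For $a=\pm1$ and $z$ in the slit upper half-plane, define
$$\chi_a(z)=e^{ia\varphi}\,e^{r(z,z)/2}\sum_{p:\ \sum p_j=-a}\operatorname{sg}(p)\,e^{W(p)+aU_p(z)}.\tag{6.5}$$

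**Proposition 6.2.** *The formulae $f=\frac12(\chi_++\chi_-)$ and $f^*=\frac1{2i}(\chi_+-\chi_-)$ define a solution of $(\mathrm P_k)$. If $\Theta\ne0$, then this solution is nonzero, and $\mathcal A_k(e)$ is the derivative of $\log|G|$ as $v_k$ moves in the direction $e$.*

*Proof. The real line.* At infinity, $e^{aU_p}\sim1/z$. On the interval $(x_j,x_{j+1})$, with $x_0=-\infty$ and $x_{n+1}=\infty$, each term of (6.5) has argument
$$a\varphi+a\pi\sum_{i>j}p_i\equiv(-1)^ja\varphi\pmod\pi .$$
This is (3.2), with branch cuts along the intervals of odd index.

At a point $x_j$ with $j\notin B$, the function $\chi_a$ is $(z-x_j)^{ap_j}$ times a holomorphic function. Since $p_j=\varepsilon_j\kappa$ for $j\ne k$, and $p_k=\varepsilon_k(\kappa-1)$, the types at these points are as required.

*The slits.* Let $j\in B$. Substitute (6.4) into (6.5), and change the summation index to $q=p+a\mathbf 1_j$. Its range is the same for both values of $a$. Since $W(q)=W(p)+a(Mp)_j+\frac12M_{jj}$, we get
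$$\chi_a=\frac{e^{\Xi(\zeta,\zeta)/2}}{2\zeta}\sum_qd_a(q)\,e^{W(q)}\,e^{a(U_q(z)-U_q(w_j))}.\tag{6.6}$$
Put $\nu=q-\kappa\varepsilon\in\mathbb Z^n$. By (6.3), $\operatorname{Im}U_q(w_j)=-\varphi+\pi(\frac12\nu_j+\sum_{i>j}\nu_i)$, so the phases in (6.6) are
$$d_a(q)=e^{-i\pi/4}\operatorname{sg}(q-a\mathbf 1_j)\,i^{a\nu_j}(-1)^{\sum_{i>j}\nu_i}.$$

The integer $\nu_j$ is odd if $j\ne k$ and even if $j=k$. In both cases, the definition of $\operatorname{sg}$ gives $d_-=s_jd_+$. Hence $\chi_-(\zeta)=-s_j\chi_+(-\zeta)$, and this identity continues analytically along the slit.

If $s_j=1$, the identity says that $f$ changes sign across the slit while $f^*$ does not. If $s_j=-1$, the roles are exchanged. Together with the cuts on $\mathbb R$, this shows that $f$ is ramified exactly at $v_1,\dots,v_n$.

The ramified function, $f$ or $if^*$, is the odd part of $\chi_+$ in $\zeta$. By (6.6), it equals
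$$\frac1{2\zeta}\sum_qd_+(q)e^{W(q)}\Big(1+\Big(b+\tfrac12\big(\textstyle\sum_i\alpha_iq_i\big)^2\Big)\zeta^2+\dots\Big).\tag{6.7}$$
We have $d_+\in e^{i\pi/4}\mathbb R$ if $j\neq k$, and $d_+\in e^{-i\pi/4}\mathbb R$ if $j=k$. For either sign of $s_j$, this means spin type and disorder type, respectively. Thus $f$ solves $(\mathrm P_k)$.

*The coefficient for $k\in B$.* Take $j=k$. Then $q=\kappa\varepsilon+2m'$, where $m'$ runs over the lattice in (1.3). Up to a factor independent of $m'$,
$$d_+(q)=\prod_j(-s_j)^{m_j'}=\prod_js_j^{m_j'}.$$
So the leading coefficient in (6.7) is a nonzero multiple of $\Theta$. By Lemma 6.1, the ratio of the next coefficient to the leading one is $4\partial_{w_k}\log G$. Conjugating if $s_k=-1$, we obtain $f_1/f_0=4\partial_{v_k}\log G$, as claimed.

*The coefficient for $k\notin B$.* Take $a=\varepsilon_k$ and $q=p+a\mathbf 1_k=\kappa\varepsilon+2m$. Up to a constant phase, $(z-x_k)^{1-\kappa}\chi_a$ equals
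$$\sum_m\Big(\prod_js_j^{m_j}\Big)e^{W(q)}\Big(1+\Big(a\sum_{j\ne k}q_jT_j'(x_k)+\kappa\,\partial_1r(x_k,x_k)\Big)(z-x_k)+\dots\Big),$$
where $\partial_1$ acts on the first argument. Since $q_k=a\kappa$, the coefficient of $z-x_k$ in the bracket is $\kappa^{-1}\partial W(q)/\partial x_k$. As $Z$ does not depend on $x_k$, we get $\kappa f_1/f_0=\partial_{x_k}\log G$. ∎

### 6.3. Proof of Proposition 5.1

(ii) As the slits shrink, $Y\to\prod_{j\in B}(z-x_j)$. Hence $|\det\mathsf P|\to\prod|x_i-x_j|^{-1}$, with the product over pairs in $B$, and so $Z\sim\prod_{j\in B}(y_j/2)^{-1/8}$. Also, $T_i\to\log(z-x_i)$ away from the slits.

Near $I_j$, write $T_i'=\psi_i(z)((z-x_j)^2+y_j^2)^{-1/2}$. The holomorphic function $\psi_i$ tends to $(z-x_j)/(z-x_i)$, and the period condition gives $\psi_i(x_j)=\delta_{ij}+O(y_j^2)$. Integrating up to the tip of the slit, we find that
$$M_{ij}\to\log|x_i-x_j|\ \ (i\ne j),\qquad M_{jj}=\log(y_j/2)+o(1)\ \ (j\in B),\qquad M_{jj}\to0\ \ (j\notin B).$$
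Since $(\kappa\varepsilon_j+2m_j)^2-\kappa^2\ge4(1-\kappa)m_j^2$, the term $m=0$ dominates $\Theta$. This gives (ii).

(i) By Proposition 6.2, the continuous function $G/\widetilde G$ is locally constant wherever it is nonzero. By (ii), it is positive somewhere in the chamber. As the chamber is connected, $G/\widetilde G$ is a positive constant.

(iii) Let $\mathsf K,\mathsf K'$ be the complete elliptic integrals of modulus $\mathsf k$, so that $\mathsf q=e^{-\pi\mathsf K'/\mathsf K}$. Put $d=|w_1-\bar w_2|$. The cross-ratio of the four branch points is $\mathsf k^2$, and the standard reduction to Legendre form gives
$$\Big|\oint_{I_1}\frac{dz}Y\Big|=\frac{4\mathsf K'}d,\qquad\Big|\int_{w_1}^{w_2}\frac{dz}Y\Big|=\frac{2\mathsf K}d .$$
The two rows of $\mathsf P$ add up to $(0,1)$, so $|\det\mathsf P|=2\mathsf K'/(\pi d)$ and
$$Z=(4y_1y_2\mathsf k^2)^{-1/8}(\pi/\mathsf K')^{1/2}.$$

The function $T_1'-T_2'$ is a multiple of $1/Y$, and by (6.3) its integral from $w_1$ to $w_2$ is real. Hence $W(p,-p)=-\pi p^2\mathsf K/(2\mathsf K')$. Poisson summation gives
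$$\Theta=\sum_{m\in\mathbb Z}(s_1s_2)^me^{-2\pi(m+\varphi/\pi)^2\mathsf K/\mathsf K'}=\Big(\frac{\mathsf K'}{2\mathsf K}\Big)^{1/2}\sum_\nu\mathsf q^{\nu^2/2}\cos2\nu\varphi,$$
with $\nu$ as in Theorem 1.1. It remains to use $\sum_{\nu\in\mathbb Z}\mathsf q^{\nu^2}=(2\mathsf K/\pi)^{1/2}$. ∎

## 7. Appendix: the Cauchy kernel in the presence of a defect

*Proof of Lemma 4.1.* In each horizontal row of corners, take the Fourier transforms $\sum X(c)e^{-i\theta\operatorname{Re}c}$, $\theta\in[0,2\pi]$, separately over left and right corners. By (2.2), the vector $(\hat X_L,\hat X_R)$ is carried upwards across a layer of horizontal or vertical edges by, respectively,
$$\begin{pmatrix}C&Se^{-i\theta/2}\\Se^{i\theta/2}&C\end{pmatrix},\qquad\begin{pmatrix}C&-Se^{i\theta/2}\\-Se^{-i\theta/2}&C\end{pmatrix}.$$
Here $C,S>0$ depend on the layer, and $C^2-S^2=1$. For critical couplings, $S=1$.

A critical horizontal layer followed by a critical vertical one has the matrix
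$$(2-\cos\theta)\,\mathrm{Id}+2i\sin\tfrac\theta2\begin{pmatrix}-\cos\frac\theta2&-\sqrt2\\ \sqrt2&\cos\frac\theta2\end{pmatrix}.$$
Its eigenvalues are $e^{\mp\gamma}$, where $\sinh\frac\gamma2=\sin\frac\theta2$. The corresponding eigenvectors have slopes
$$\hat X_L/\hat X_R=2^{-1/2}\Big(-\cos\tfrac\theta2\pm i\sqrt{1+\sin^2\tfrac\theta2}\Big).$$
These slopes lie in the open upper and lower halves of the unit circle, respectively, and are analytic on the closed interval $[0,2\pi]$.

Let $\psi^+$ be the solution given by the first eigenvector above the defect, and $\psi^-$ the solution given by the second eigenvector below it. Every layer acts on slopes as a hyperbolic map of the circle with antipodal fixed points. The attracting one, $e^{-i\theta/2}$ or $-e^{i\theta/2}$, lies in the closed lower half. So each layer preserves the open lower half-circle, and its inverse preserves the open upper one. The slopes of $\psi^+$ and $\psi^-$ therefore differ in every row, and $\det(\psi^+,\psi^-)\ne0$ on all of $[0,2\pi]$.

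The Green function of the recursion is built from products of $\psi^+$ and $\psi^-$, divided by this determinant. Between heights $y$ and $y'$, each of its entries is thus a sum of boundedly many terms $A(\theta)e^{-d\gamma(\theta)}$. Here $d\ge\max(0,|y-y'|-\mathrm{const})$, and $A$ belongs to a fixed finite family of functions analytic on $[0,2\pi]$.

Since $\gamma(\theta)\asymp\min(\theta,2\pi-\theta)$, we have for $j=0,1$
$$\Big|\int_0^{2\pi}(e^{i\theta}-1)^jA(\theta)e^{-d\gamma(\theta)}e^{i\theta x}\,d\theta\Big|\le\frac{\mathrm{const}}{(1+d+|x|)^{j+1}} .$$
The decay in $d$ follows by taking absolute values, and the decay in $x$ by integrating by parts $j+1$ times. Hence, on finitely supported functions, the operator (2.2) has a left inverse whose kernel is $O(|c-c'|^{-1})$, with horizontal differences $O(|c-c'|^{-2})$.

The lemma is trivial for bounded $R$. For large $R$, multiply $X$ by a cutoff function that equals $1$ on $D(c,R/3)$, vanishes outside $D(c,2R/3)$, and has gradient $O(1/R)$. The product fails (2.2) only at distance of order $R$ from $c$, and the errors have total size $O(R^{-1}\sum|X|)$. Applying the left inverse gives both estimates. ∎
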